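# Convergence of degenerating Ricci-flat metrics on hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be any nef class on a compact hyperkähler manifold, for instance a K3 surface. We prove that the Ricci-flat metrics in the classes $\alpha+t\beta$ converge as $t\to0^+$, both as currents and in the measured Gromov–Hausdorff sense, to limits independent of the Kähler class $\beta$. This solves Tosatti's convergence problem for hyperkähler manifolds. On an arbitrary Calabi–Yau manifold we prove the same when $\alpha^2=0$ or when $\alpha$ contains a positive current with bounded potentials. We also show that the metrics collapse to a point exactly when $\alpha$ contains a unique positive current.

## 1. Introduction

Let $X$ be a Calabi–Yau manifold: a compact connected Kähler manifold of dimension $n\ge2$ with $c_1(X)=0$ in $H^2(X,\mathbb R)$. By Yau's theorem [Y], each Kähler class $\kappa$ contains a unique Ricci-flat Kähler form $\Theta_\kappa$. It satisfies $\Theta_\kappa^n=\kappa^n\mu$, where the smooth probability measure $\mu$ does not depend on $\kappa$. Let $d_\kappa$ be its distance function.

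Let $\alpha$ be nef and $\beta$ Kähler. As $t\to0^+$, the metrics $\Theta_{\alpha+t\beta}$ have subsequential limits, as currents and as metric spaces. Tosatti's convergence problem (see the surveys [T3, T4]) asks whether these limits are independent of the subsequence and of $\beta$.

**Definition.** The Ricci-flat metrics *converge at $\alpha$* if there are a closed positive current $T_\alpha\in\alpha$, a function $d_\alpha\in L^1(X\times X)$ and a compact metric measure space $Z_\alpha$ with the following property. Let $\kappa_i=\alpha+t_i\beta_i$, where $t_i\to0^+$ and the Kähler classes $\beta_i$ converge to a Kähler class. Then

- $\Theta_{\kappa_i}\to T_\alpha$ as currents;
- $d_{\kappa_i}\to d_\alpha$ in $L^1(X\times X)$;
- $(X,d_{\kappa_i},\mu)\to Z_\alpha$ in the measured Gromov–Hausdorff sense.

### Previous results

To my knowledge, convergence as currents was known in the following situations, apart from flat manifolds and products of known cases.

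1. **Big classes**, by Tosatti [T1], Boucksom–Eyssidieux–Guedj–Zeriahi [BEGZ] and Collins–Tosatti [CT]. For the metric limit see [RZ, CT].
2. **Classes pulled back from the base of a fibration**, by Gross–Wilson [GW] and Tosatti [T2]. For the metric limit see Tosatti–Zhang [TZ] and Song–Tian–Zhang [STZ].
3. **Rigid classes**, meaning classes with exactly one closed positive current. Here weak convergence is automatic. Rigidity was proved by Cantat [C] for eigenclasses of hyperbolic K3 automorphisms. Filip–Tosatti [FT] proved it for irrational isotropic Néron–Severi classes on projective K3 surfaces of Picard rank at least 3 without $(-2)$-curves. Sibony–Soldatenkov–Verbitsky [SSV] proved it for very general isotropic nef classes on hyperkähler manifolds with $b_2\ge7$.

For K3 surfaces, the possible collapsed limits after rescaling to unit diameter are classified [SZ]. The recent work on abundance (see [HL]) bears on the analogous conjecture for the Kähler–Ricci flow [T5], but gives no fibration for an irrational class.

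The three cases are not exhaustive, even for K3 surfaces. Choose a lattice $\Gamma\subset\mathbb C^2$ such that $z_1(\Gamma)$ is a dense subgroup of $\mathbb Z+i\mathbb R$. Consider the forms $\chi(\operatorname{Re}z_1)\,i\,dz_1\wedge d\bar z_1$, where $\chi\ge0$ is smooth, even, 1-periodic, of mean one, and zero near $\frac12\mathbb Z$. They descend to cohomologous semipositive forms on the Kummer surface of $\mathbb C^2/\Gamma$. Their class has square zero, is not rigid, and is not proportional to a rational class.

### New results

**Theorem A.** *On a compact hyperkähler (irreducible holomorphic symplectic) manifold, the Ricci-flat metrics converge at every nef class.*

Fix a Kähler form $\omega_0$, and let $\langle\cdot\rangle$ denote the non-pluripolar product. Say that a nef class $\alpha$ satisfies $(\mathrm M_r)$ if it contains a closed positive current $T$ with
$$\int_X\langle T^j\rangle\wedge\omega_0^{n-j}=\alpha^j\cdot\omega_0^{n-j}\qquad(1\le j\le r).$$

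**Theorem B.** *On any Calabi–Yau manifold, the Ricci-flat metrics converge at the nef class $\alpha$ in each of these cases:*

*(a) $\alpha$ satisfies $(\mathrm M_n)$, for example if it contains a positive current with bounded potentials;*

*(b) $\alpha^2\cdot\omega_0^{n-2}=0$;*

*(c) $\alpha$ is rigid.*

**Theorem C.** *Let $\alpha$ be nef and $\beta$ Kähler on a Calabi–Yau manifold. Then $\operatorname{diam}(X,\Theta_{\alpha+t\beta})\to0$ as $t\to0^+$ if and only if $\alpha$ is rigid.*

Tosatti also conjectures that every nef class on a Calabi–Yau manifold contains a positive current with bounded potentials [T3, T4]. By Theorem B(a), that conjecture implies convergence in full. I do not prove it. On general Calabi–Yau manifolds the problem remains open for non-rigid classes that fail $(\mathrm M_n)$, if any exist.

### Method

Tô [Tô] proves a comparison principle for Monge–Ampère equations whose background forms $\theta_t$ all dominate one form $\theta$. A singular $\theta$-psh function is then admissible for all the equations at once. He mixes such a function into a subsolution by a convex combination, and controls the result by the concavity of $\log\det$.

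Our argument, for classes of volume zero, also uses a convex combination and this concavity. The midpoint of two subsequential limits is admissible in every nearby Kähler class. Testing both sequences against it gives a comparison principle between limits taken at unrelated scales (Proposition 6.1). Concavity of $\log\det$ lets us linearize that principle uniformly (Lemma 3.2). This identifies the limits of the potentials and of the Green operators, and the Green operators determine the distances.

## 2. Notation and quoted results

Write $dd^c=i\partial\bar\partial$ and fix a smooth closed form $\theta\in\alpha$. For a $\theta$-psh function $\psi$ put $T_\psi=\theta+dd^c\psi$. Let $V$ be the largest nonpositive $\theta$-psh function. We say $\psi$ has *minimal singularities* if $V-C\le\psi\le V+C$. Differences of such functions are defined off the pluripolar set $\{V=-\infty\}$. All $L^r$ norms are taken with respect to $\mu$.

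**(F1) Compactness** [GZ]. For fixed $A$, the $A\omega_0$-psh functions with supremum $0$ form a compact subset of $L^1$. They satisfy $\int e^{-b\rho}d\mu\le C$ for uniform $b,C>0$. If such functions $\rho_i$ converge to $\rho$ in $L^1$, then $\limsup\rho_i\le\rho$ everywhere.

**(F2) Non-pluripolar products** [BEGZ, §1]. They are closed, positive, multilinear and local in the plurifine topology, and they give no mass to pluripolar sets. In degree one, $\langle T_\psi\rangle=\mathbf 1_{\{\psi>-\infty\}}T_\psi$. Nef and big classes satisfy $(\mathrm M_n)$.

**(F3) Monotonicity** [WN; DDL, Theorem 1.1]. The total mass of a non-pluripolar product of $n$ currents does not decrease when they are replaced by less singular currents in the same classes.

Comparing $T+\delta\omega_0$ with a Kähler form shows that "$\le$" always holds in $(\mathrm M_r)$. So if $\alpha$ satisfies $(\mathrm M_r)$, the equalities hold for every current in $\alpha$ with minimal singularities.

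**(F4) Regularization** [D, GZ]. In a Kähler class, every bounded potential is a decreasing limit of smooth Kähler potentials. Along such sequences, Monge–Ampère products converge weakly, also after multiplication by a continuous function of the potentials. Every big class contains a positive current whose potential is smooth off a proper analytic set and tends to $-\infty$ along it.

**(F5) Riemannian estimates.** Let $\Theta$ be Ricci-flat, with class in a fixed bounded set. Its diameter is at most a uniform constant $D$ [T1]. Put $\Delta=\operatorname{tr}_\Theta dd^c$, which is half the Laplace–Beltrami operator. Define the Green operator $G$ by $-\Delta Gh=h-\int h\,d\mu$ and $\int Gh\,d\mu=0$.

- The kernel of $G$ with respect to $\mu$ is at least $-C_n\operatorname{diam}(\Theta)^2$ [BM, Theorem 3.2]. The kernel has mean zero, so $G$ is uniformly bounded on every $L^r$, $1\le r\le\infty$.
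- By Bishop–Gromov, $\mu(B(x,r))\ge(r/D)^{2n}$ for $r\le D$.
- With the Li–Yau bounds [LY], it follows that the kernel $p_\tau$ of $e^{\tau\Delta}$ satisfies
$$|2\tau\log p_\tau(x,y)+d(x,y)^2|\le\epsilon(\tau),\tag{2.1}$$
where $\epsilon(\tau)$ depends only on $\tau,n,D$ and tends to $0$ with $\tau$.

**(F6) Hyperkähler manifolds** [Be; Bo, §4; H]. Let $n=2m$, and scale the holomorphic symplectic form $\sigma$ so that $(\sigma\wedge\bar\sigma)^m=\mu$. Every Ricci-flat Kähler metric has holonomy $Sp(m)$ and makes $\sigma$ parallel. The form $\Lambda=(\sigma\wedge\bar\sigma)^{m-1}$ is closed, and its product with two semipositive $(1,1)$-forms is nonnegative. The pairing
$$Q(\gamma,\gamma')=\int\gamma\wedge\gamma'\wedge\Lambda$$
has Lorentzian signature on $H^{1,1}(X,\mathbb R)$, and the classes in its positive cone are big.

**(F7) Alexandrov's inequality.** At a point, let $\omega>0$ and let $\Xi$ be a product of $n-2$ positive $(1,1)$-forms. If $\xi$ is a real $(1,1)$-form with $\xi\wedge\omega\wedge\Xi=0$, then $\xi^2\wedge\Xi\le0$.

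## 3. Two uniform estimates

A *ray sequence with direction $\omega$* is a sequence $\theta_i=\theta+t_i\omega_i$, where $t_i\to0^+$ and the Kähler forms $\omega_i$ converge smoothly to the Kähler form $\omega$. Every sequence $\kappa_i$ in the Definition has representatives of this form. Note that $\theta_i\ge\theta$.

For a smooth $f>0$ with $\int f\,d\mu=1$, let $\varphi_{i,f}$ be the Kähler potential given by Yau's theorem with
$$(\theta_i+dd^c\varphi_{i,f})^n=\Big(\int\theta_i^n\Big)f\mu,\qquad\int\varphi_{i,f}\,d\mu=0.$$
The form $\Theta_i=\theta_i+dd^c\varphi_{i,1}$ is Ricci-flat. Let $\Delta_i$, $G_i$ and $d_i$ be its Laplacian, Green operator and distance.

The first estimate is known [BEGZ, FGS]. We give a short proof by convex combinations. The use of auxiliary equations follows Guo–Phong–Tong [GPT] and work of Guedj–Lu.

**Lemma 3.1.** *We have $V-C\le\varphi_{i,f}\le C$ with $C$ independent of $i$. Hence every $L^1$ cluster point of $(\varphi_{i,f})_i$ is $\theta$-psh with minimal singularities.*

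*Proof.* Take $b$ from (F1) and put $b_k=b/(2(k+1)^2)$, so that $\sum_{k\ge0}b_k\le b$. Define inductively
$$f_k=Z_k^{-1}f\exp\Big(-\sum_{j<k}b_j\rho_j\Big),\qquad \rho_k=\varphi_{i,f_k}-\sup\varphi_{i,f_k},$$
where $Z_k$ makes $\int f_k\,d\mu=1$. Hölder's inequality and (F1) give $1\le Z_k\le C$.

Let $x$ maximize $\frac12V+\frac12\rho_{k+1}-\rho_k$. Up to a constant, $2\rho_k-\rho_{k+1}$ touches the $\theta_i$-psh function $V$ from above at $x$. So at $x$,
$$\theta_i+dd^c\rho_{k+1}\le2(\theta_i+dd^c\rho_k).$$
Taking determinants gives $f_{k+1}(x)\le2^nf_k(x)$, hence $-\rho_k(x)\le C/b_k$. Since $V\le0$ and $\rho_{k+1}\le0$, we obtain on all of $X$
$$\rho_k\ge\tfrac12V+\tfrac12\rho_{k+1}-C/b_k.$$
Iterating,
$$\rho_0\ge(1-2^{-k})V+2^{-k}\rho_k-C\sum_j2^{-j}/b_j.$$
The series converges, and $2^{-k}\rho_k\to0$ in $L^1$. Thus $\rho_0\ge V-C$ almost everywhere, hence everywhere. Finally $0\le\sup\varphi_{i,f}\le C$ by (F1). ∎

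**Lemma 3.2.** *Let $h$ be smooth with mean zero, and let $s>0$ satisfy $s\|h\|_\infty\le\frac12$. Then, uniformly in $i$,*
$$\|\varphi_{i,1+sh}-\varphi_{i,1}+sG_ih\|_1\le Cs^2\|h\|_\infty^2.\tag{3.1}$$
*Moreover, $(G_i)$ has a subsequence that converges strongly on $L^2$.*

*Proof.* Put $v=\varphi_{i,1+sh}-\varphi_{i,1}$. Concavity of $\log\det$ gives
$$\Delta_iv-\log(1+sh)\ge0.$$
The integral of this nonnegative function is $-\int\log(1+sh)\,d\mu$. Since $|\log(1+sh)-sh|\le s^2\|h\|_\infty^2$, we get $\|\Delta_iv-sh\|_1\le2s^2\|h\|_\infty^2$. Applying $G_i$ gives (3.1).

By (3.1) and (F1), the sequence $(G_ih)_i$ lies within $O(s)$ of a precompact subset of $L^1$, for every small $s$. So it is precompact in $L^1$. It is bounded in $L^\infty$, hence also precompact in $L^2$. The $G_i$ are uniformly bounded and vanish on constants, so a diagonal argument over a countable dense set of functions $h$ finishes the proof. ∎

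## 4. Rigidity or full mass

**Lemma 4.1.** *Let $S$ be a closed positive current of bidimension $(1,1)$ with no mass on proper analytic subsets. Then $\int S\wedge\gamma\ge0$ for every smooth closed $(1,1)$-form $\gamma$ with pseudoeffective class.*

*Proof.* By continuity we may assume the class is big. Choose $\rho$ as in (F4) with $\gamma+dd^c\rho\ge0$. Let $\zeta$ be smooth, convex and nondecreasing, constant on $(-\infty,-1]$ and equal to the identity on $[0,\infty)$. Then $\zeta(\rho+L)$ is smooth, and
$$\gamma+dd^c\zeta(\rho+L)\ge(1-\zeta'(\rho+L))\gamma\ge-C\,\mathbf 1_{\{\rho<-L\}}\omega_0.$$
Integrate against $S$ and let $L\to\infty$. ∎

The next argument uses the Hodge index theorem in the manner of Dinh–Sibony [DS].

**Lemma 4.2.** *Suppose that $\alpha^2\cdot\omega_0^{n-2}=0$, or that $X$ is hyperkähler and $Q(\alpha,\alpha)=0$. Then $\alpha$ is rigid or satisfies $(\mathrm M_1)$.*

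*Proof.* In the first case, define $Q$ as in (F6) with $\Lambda=\omega_0^{n-2}$. In both cases $Q$ is Lorentzian and $Q(\alpha,\alpha)=0$.

Suppose $\alpha$ is not rigid. Then $\alpha\ne0$, and there are $\theta$-psh functions $\varphi,\varphi'$ with $u=\varphi'-\varphi$ nonconstant. The function $\phi=\log(e^\varphi+e^{\varphi'})$ is $\theta$-psh and
$$T_\phi\ge\frac{e^u}{(1+e^u)^2}\,i\partial u\wedge\bar\partial u.$$
For smooth local potentials this is a direct computation. The general case follows by convolution and Fatou's lemma, since $u\in W^{1,1}$. The right side is absolutely continuous and nonzero, so $R=\langle T_\phi\rangle\ne0$.

Let $\gamma$ be the class of $R$. Lemma 4.1, applied to $R\wedge\Lambda$, gives $Q(\gamma,\gamma)\ge0$. The classes $\gamma$ and $\alpha-\gamma$ are pseudoeffective and $\alpha$ is nef. So $Q(\gamma,\alpha)$ and $Q(\alpha-\gamma,\alpha)$ are nonnegative. Their sum is zero, so $Q(\gamma,\alpha)=0$.

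In a Lorentzian space these conditions force $\gamma=c\alpha$, and $c>0$ because $R\ne0$. The current $R/c\in\alpha$ gives no mass to pluripolar sets, which proves $(\mathrm M_1)$. ∎

If $\alpha^2\cdot\omega_0^{n-2}=0$, then $(\mathrm M_1)$ implies $(\mathrm M_n)$, since both sides vanish for $j\ge2$. If $X$ is hyperkähler and $Q(\alpha,\alpha)>0$, then $\alpha$ is big and satisfies $(\mathrm M_n)$. So every non-rigid class in Theorems A and B falls under one of two settings, with $\alpha\neq0$.

- **Setting I.** $\alpha$ satisfies $(\mathrm M_n)$. Put $p=n$ and $\Lambda=1$.
- **Setting II.** $X$ is hyperkähler, $Q(\alpha,\alpha)=0$, and $\alpha$ satisfies $(\mathrm M_1)$. Put $p=2$ and take $\Lambda$ from (F6).

We work in one of these settings through Section 6.

Let $\nu$ be the largest $j\le p$ with $\alpha^j\cdot\omega^{p-j}\cdot\Lambda>0$, and put $\ell=p-\nu$. The number $\nu\ge1$ does not depend on the Kähler form $\omega$, because $\alpha$ is nef and any two Kähler forms are comparable. In Setting II, $\nu=\ell=1$.

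The next lemma is the reason that $(\mathrm M_1)$ suffices on hyperkähler manifolds.

**Lemma 4.3.** *If $\Theta$ is a Kähler form with $\Theta^n=(\int\Theta^n)f\mu$, then*
$$\frac{\Theta^p\wedge\Lambda}{\int\Theta^p\wedge\Lambda}\ge f^{p/n}\mu.$$

*Proof.* In Setting I this is an equality. In Setting II, choose at a point a $\Theta$-unitary coframe in which $\sigma=\sum_{j=1}^m s_j\,dz_{2j-1}\wedge dz_{2j}$ with $s_j>0$. For dimensional constants $c,c'>0$,
$$\Theta^2\wedge\Lambda=c\Big(\sum_j s_j^{-2}\Big)\mu,\qquad\Theta^n=c'\Big(\prod_j s_j^{-2}\Big)\mu.$$
The arithmetic–geometric mean inequality gives
$$\Theta^2\wedge\Lambda\ge c''(\Theta^n/\mu)^{1/m}\mu,$$
with equality when all the $s_j$ agree. By (F6) they agree for the Ricci-flat metric in the class of $\Theta$. Integrating that equality gives $\int\Theta^2\wedge\Lambda=c''(\int\Theta^n)^{1/m}$, and the lemma follows. ∎

**Lemma 4.4.** *Assume $(\mathrm M_r)$. Let $\varphi,\varphi'\le-1$ have minimal singularities, and put $\psi=\frac12(\varphi+\varphi')$. Fix a countable family of bounded continuous functions $F$ on $(-\infty,0]^2$.*

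*There are smooth, strictly $(\theta+\omega_0/k)$-psh functions $\phi_k,\phi'_k\le0$ such that, with $\psi_k=\frac12(\phi_k+\phi'_k)$ and $\Omega_k=\theta+\omega_0/k+dd^c\psi_k$,*
$$F(\phi_k,\phi'_k)\,\Omega_k^j\longrightarrow F(\varphi,\varphi')\langle T_\psi^j\rangle$$
*weakly, for all $j\le r$ and all $F$ in the family.*

*Proof.* Fix $k$ and a smooth Kähler potential $\rho\le0$ for $\theta+\omega_0/k$. For $N\ge1$ put
$$v_N=\max(\varphi,\rho-N),\quad v'_N=\max(\varphi',\rho-N),\quad S_N=\theta+\omega_0/k+\tfrac12dd^c(v_N+v'_N).$$
On the plurifine open set $O_N=\{\min(\varphi,\varphi')>\rho-N\}$ we have $S_N^j=\langle(T_\psi+\omega_0/k)^j\rangle$. These two currents have the same total mass, by $(\mathrm M_r)$ and multilinearity. The sets $O_N$ increase to the complement of a pluripolar set, so the masses outside $O_N$ tend to zero. Hence, as $N\to\infty$,
$$F(v_N,v'_N)S_N^j\to F(\varphi,\varphi')\langle(T_\psi+\omega_0/k)^j\rangle$$
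in total variation. The limit is within $O(1/k)$ of $F(\varphi,\varphi')\langle T_\psi^j\rangle$. Now regularize $v_N$ and $v'_N$ by (F4), and take a diagonal sequence. ∎

Taking $F=1$ shows that $\langle T_\psi^j\rangle$ represents $\alpha^j$ for $j\le r$. So in both settings, for every Kähler form $\omega$ and every $\psi$ with minimal singularities,
$$M_\omega(\psi)=\frac{\langle T_\psi^\nu\rangle\wedge\omega^\ell\wedge\Lambda}{\alpha^\nu\cdot\omega^\ell\cdot\Lambda}$$
is a probability measure.

## 5. Independence of the direction

**Proposition 5.1.** *Let $\varphi,\varphi'$ have minimal singularities, and put $u=\varphi'-\varphi$ and $\psi=\frac12(\varphi+\varphi')$. The probability measure $u_*M_\omega(\psi)$ on $\mathbb R$ does not depend on $\omega$.*

*Proof.* We may assume $\ell\ge1$ and, after subtracting a common constant, $\varphi,\varphi'\le-1$. Let $\chi:\mathbb R\to[0,1]$ be smooth and nondecreasing, with bounded derivative. It suffices to show that
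$$c(\omega)=\int\chi(u)\,M_\omega(\psi)$$
is independent of $\omega$.

Apply Lemma 4.4 with the functions $\chi(y-x)$ and $1-e^{(x+y)/(2L)}$, for $L=1,2,\dots$. Put $u_k=\phi'_k-\phi_k$. Since $-dd^cu_k\le2\Omega_k$, integration by parts gives
$$\int\chi'(u_k)\,du_k\wedge d^cu_k\wedge\Omega_k^\nu\wedge\omega^{\ell-1}\wedge\Lambda\le2\int\Omega_k^{\nu+1}\wedge\omega^{\ell-1}\wedge\Lambda\longrightarrow0.\tag{5.1}$$
The limit is zero by the definition of $\nu$.

**Setting II.** Let $\eta$ be a smooth 1-form. Stokes' theorem, Cauchy–Schwarz and (5.1) give
$$\int\chi(u_k)\,\Omega_k\wedge\Lambda\wedge d\eta\to0.$$
So $S=\chi(u)T_\psi\wedge\Lambda$ is closed. Define $\gamma\in H^{1,1}(X,\mathbb R)$ by $Q(\gamma,\cdot)=\int S\wedge\cdot$.

Lemma 4.1 applies to $S$ and to $T_\psi\wedge\Lambda-S$. By (F6), both $\gamma$ and $\alpha-\gamma$ therefore pair nonnegatively with the positive cone. By self-duality they lie in its closure. The isotropic vector $\alpha$ spans an extremal ray of that closed cone, so $\gamma=c\alpha$ for some $c$. Hence $c(\omega)=c$ for every $\omega$.

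**Setting I.** Fix $\omega$, and drop the index $k$ from $\Omega_k$. All limits below are as $k\to\infty$. Put
$$W_j=\Omega^j\wedge\omega^{n-j},\qquad E_j(v,w)=\int dv\wedge d^cw\wedge\Omega^j\wedge\omega^{n-1-j},\qquad E_j(v)=E_j(v,v).$$
The measures $W_j$ have bounded mass. Call a sequence $v=(v_k)$ of smooth $[0,1]$-valued functions

- *$j$-flat* if $E_j(v)\to0$;
- *$j$-constant* if $\int(v-c_k)^2W_j\to0$ for some constants $c_k\in[0,1]$.

*Step 1. A sequence that is $j$-flat and $j$-constant is $(j+1)$-constant.*

Put $w=v-c_k$ and $\Phi=\Omega^j\wedge\omega^{n-1-j}$. Integrating by parts and completing the square,
$$\int w^2e^{\psi_k/L}dd^c\psi_k\wedge\Phi=-\int e^{\psi_k/L}\Big(2w\,dw+\frac{w^2}{L}d\psi_k\Big)\wedge d^c\psi_k\wedge\Phi\le LE_j(v).$$
Since $\theta+\omega_0/k\le C\omega$ and $w^2\le1$, it follows that
$$\int w^2W_{j+1}\le C\int w^2W_j+LE_j(v)+\int(1-e^{\psi_k/L})W_{j+1}.$$
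The first two terms tend to zero. The last tends to $\int(1-e^{\psi/L})\langle T_\psi^{j+1}\rangle\wedge\omega^{n-j-1}$, which tends to zero as $L\to\infty$.

*Step 2. Let $1\le j\le n-1$ and let $v$ be $j$-flat. There is a sequence $\tilde v$, both $j$-flat and $(j-1)$-flat, such that*
$$\int(v-\tilde v)^2W_{j+1}\to0,\qquad\int(v-\tilde v)\,\Omega^j\wedge\gamma\wedge\omega^{n-1-j}\to0\tag{5.2}$$
*for every smooth closed real $(1,1)$-form $\gamma$.*

Choose $\varepsilon=\varepsilon_k\to0^+$ with $E_j(v)/\varepsilon\to0$, and put $\Xi=\Omega^{j-1}\wedge\omega^{n-1-j}$. Let $\tilde v$ solve the linear elliptic equation
$$dd^c\tilde v\wedge\omega\wedge\Xi=\varepsilon(\tilde v-v)W_j.$$
The maximum principle gives $0\le\tilde v\le1$. Multiplying by $\tilde v$ and integrating gives $E_{j-1}(\tilde v)\le C\varepsilon$.

The form $\xi=(v-\tilde v)\Omega+\varepsilon^{-1}dd^c\tilde v$ satisfies $\xi\wedge\omega\wedge\Xi=0$. So $\xi^2\wedge\Xi\le0$ by (F7). By Stokes' theorem,
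$$\int\xi^2\wedge\Xi=\int(v-\tilde v)^2W_{j+1}-2\varepsilon^{-1}E_j(v-\tilde v,\tilde v).$$
Since $2E_j(v-\tilde v,\tilde v)\le E_j(v)-E_j(\tilde v)$, we get
$$-\int\xi^2\wedge\Xi+\int(v-\tilde v)^2W_{j+1}+\varepsilon^{-1}E_j(\tilde v)\le\varepsilon^{-1}E_j(v)\to0.$$
The three terms on the left are nonnegative, so each tends to zero.

It remains to prove the second limit in (5.2). Write pointwise $\gamma=\gamma_0+a\omega$ with $\gamma_0\wedge\omega\wedge\Xi=0$. Then $|a|\le C$, and so $0\le-\gamma_0^2\wedge\Xi\le CW_{j-1}$. By Stokes' theorem, the integral in question equals $\int\xi\wedge\gamma\wedge\Xi=\int\xi\wedge\gamma_0\wedge\Xi$. By (F7) and Cauchy–Schwarz, its square is at most $-C\int\xi^2\wedge\Xi$, which tends to zero.

*Step 3. Every $j$-flat sequence is $(j+1)$-constant.*

For $j=0$, use the Poincaré inequality for $\omega$ and then Step 1. For $j\ge1$, take $\tilde v$ from Step 2. It is $j$-constant by induction, hence $(j+1)$-constant by Step 1. By the first limit in (5.2), so is $v$.

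*Step 4.* By (5.1), the sequence $v=\chi(u_k)$ is $\nu$-flat. The associated $\tilde v$ is $(\nu-1)$-flat, hence $\nu$-constant by Step 3, with constants $c_k$. So (5.2) gives
$$\int(\chi(u_k)-c_k)\,\Omega^\nu\wedge\gamma\wedge\omega^{\ell-1}\to0$$
for every closed $\gamma$. Taking $\gamma=\omega$ shows that $c_k\to c(\omega)$. Therefore
$$\int\chi(u)\langle T_\psi^\nu\rangle\wedge\gamma\wedge\omega^{\ell-1}=c(\omega)\,\alpha^\nu\cdot\gamma\cdot\omega^{\ell-1}.$$
This says that $\frac{d}{ds}\big|_{s=0}c(\omega+s\gamma)=0$. It holds for all $\omega$ and $\gamma$, so $c$ is constant on the convex set of Kähler forms. ∎

## 6. A comparison principle across scales

**Proposition 6.1.** *Take two ray sequences, with arbitrary directions $\omega$ and $\omega'$, and two smooth positive probability densities $f,f'$. Suppose that $\varphi_{i,f}\to\varphi$ in $L^1$ along the first sequence and $\varphi'_{i,f'}\to\varphi'$ in $L^1$ along the second. Put $g=f^{p/n}$ and $g'=(f')^{p/n}$. Then for every continuous nondecreasing $\chi:\mathbb R\to[0,1]$,*
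$$\int\chi(\varphi'-\varphi)(g'-g)\,d\mu\le1-\int g\,d\mu.\tag{6.1}$$

*Proof.* By Lemma 3.1, $\varphi$ and $\varphi'$ have minimal singularities. Put
$$u=\varphi'-\varphi,\qquad\psi=\tfrac12(\varphi+\varphi'),\qquad e=1-\int g\,d\mu\ge0.$$
Write $\varphi_i=\varphi_{i,f}$ and $A_i=\theta_i+dd^c\varphi_i$. After passing to a subsequence, $\varphi_i\to\varphi$ almost everywhere. Fix $a\in\mathbb R$.

Since $\theta_i\ge\theta$, the function $w=\max(\psi,\varphi_i+a/2)$ is bounded and $\theta_i$-psh. The positive measure $(\theta_i+dd^cw)^p\wedge\Lambda$ has the same total mass as $A_i^p\wedge\Lambda$, and equals it on the open set $\{\psi<\varphi_i+a/2\}$. Plurifine locality then gives
$$\int_{\{\psi>\varphi_i+a/2\}}\langle(T_\psi+t_i\omega_i)^p\rangle\wedge\Lambda\le\int_{\{\psi\ge\varphi_i+a/2\}}A_i^p\wedge\Lambda.$$
Expand the left side and keep only the term of degree $\nu$ in $T_\psi$. Then divide by
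$$\int A_i^p\wedge\Lambda=\binom p\nu t_i^\ell\big(\alpha^\nu\cdot\omega^\ell\cdot\Lambda+o(1)\big).$$
By Lemma 4.3, the normalized measure on the right is $g\mu$ plus a positive measure of mass $e$. Since $\omega_i\ge(1-o(1))\omega$, we obtain
$$(1-o(1))\,M_\omega(\psi)\{\psi>\varphi_i+a/2\}\le\int_{\{\psi\ge\varphi_i+a/2\}}g\,d\mu+e.$$

Let $i\to\infty$. On the left, use Fatou's lemma and the inequality $\limsup\varphi_i\le\varphi$, which holds at every point. On the right, use almost everywhere convergence. Since $\psi-\varphi=u/2$,
$$M_\omega(\psi)\{u>a\}\le\int_{\{u\ge a\}}g\,d\mu+e.\tag{6.2}$$
Apply the same argument to the second sequence, with the same $\psi$. Since $\psi-\varphi'=-u/2$,
$$M_{\omega'}(\psi)\{u<a\}\le\int_{\{u\le a\}}g'\,d\mu+1-\int g'\,d\mu=1-\int_{\{u>a\}}g'\,d\mu.\tag{6.3}$$

For all but countably many $a$, we have $\mu\{u=a\}=0$ and, by Proposition 5.1, the left sides of (6.2) and (6.3) add up to $1$. For these $a$,
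$$\int_{\{u>a\}}(g'-g)\,d\mu\le e.$$
By right continuity this holds for all $a$. Writing $\chi(u)=\int_0^1\mathbf 1_{\{\chi(u)>r\}}\,dr$ gives (6.1). ∎

## 7. Proofs of the theorems

### Potentials and Green operators

**Proposition 7.1.** *Suppose that $\alpha$ is rigid, or that we are in Setting I or II. There are $\varphi$ and $G$ such that, along every ray sequence, $\varphi_{i,1}\to\varphi$ in $L^1$ and $G_i\to G$ strongly on $L^2$. If $\alpha$ is rigid, then $G=0$.*

*Proof.* By (F1) and Lemma 3.2, it suffices to show that any two subsequential limits $(\varphi,G)$ and $(\varphi',G')$ coincide. They may come from different ray sequences.

Let $h,h'$ be smooth with mean zero. For small $s>0$, let $\varphi_s$ and $\varphi'_s$ be cluster points of $\varphi_{i,1+sh}$ and $\varphi'_{i,1+sh'}$ along the two subsequences. By (3.1),
$$\varphi_s=\varphi-sGh+O(s^2),\qquad\varphi'_s=\varphi'-sG'h'+O(s^2)\qquad\text{in }L^1.\tag{7.1}$$
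If $\alpha$ is rigid, there is only one $\theta$-psh function of mean zero. Then $\varphi_s=\varphi=\varphi'=\varphi'_s$, and (7.1) gives $G=G'=0$.

Otherwise, apply Proposition 6.1. Since $(1+sh)^{p/n}=1+\frac pnsh+O(s^2)$, the right side of (6.1) is $O(s^2)$. Dividing by $s$ gives
$$\int\chi(\varphi'_s-\varphi_s)(h'-h)\,d\mu\le Cs,\tag{7.2}$$
with $C$ independent of $s$ and $\chi$.

We conclude by Minty's device for monotone operators. Fix a strictly increasing Lipschitz function $\chi_0:\mathbb R\to[0,1]$. Take $h=0$ and $\chi=\chi_0$ in (7.2), and let $s\to0$. Then
$$\int\chi_0(\varphi'-\varphi)\,h'\,d\mu\le0$$
for every $h'$ of mean zero, and so also for $-h'$. Hence $\varphi'-\varphi$ is constant. Both functions have mean zero, so $\varphi'=\varphi$.

Next take general $h,h'$ and $\chi(x)=\chi_0(x/s)$. By (7.1), letting $s\to0$ gives
$$\int\chi_0(Gh-G'h')(h'-h)\,d\mu\le0.$$
Put $h'=h+\delta k$, with $k$ smooth of mean zero. Divide by $\delta>0$ and let $\delta\to0$. This gives $\int\chi_0(Gh-G'h)\,k\,d\mu\le0$ for all such $k$. As before, $Gh=G'h$. ∎

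In particular, $\Theta_i\to T_\alpha:=\theta+dd^c\varphi$. This current has minimal singularities by Lemma 3.1.

### Distances

**Lemma 7.2.** *If $G_i\to G$ strongly, then $d_i$ converges in $L^1(X\times X)$ to a function determined by $G$. This function is zero if $G=0$.*

*Proof.* The function $d_i$ is 1-Lipschitz for $\Theta_i$ in each variable. So almost everywhere
$$|\nabla_xd_i(x,y)|^2_{\omega_0}\le C\operatorname{tr}_{\omega_0}\Theta_i(x),$$
and similarly in $y$. The integral of this trace against $\omega_0^n$ is cohomological, hence bounded. Also $d_i\le D$. So $(d_i)$ is bounded in $W^{1,2}(X\times X)$ and precompact in $L^1$. Let $d$ be the almost everywhere limit of a subsequence.

Let $\Pi$ be the projection onto constants. Put $F_\tau(x)=e^{-\tau/x}$ for $x>0$, and $F_\tau(0)=0$. Then $e^{\tau\Delta_i}=\Pi+F_\tau(G_i)$. The $G_i$ are self-adjoint, nonnegative and uniformly bounded, and $F_\tau$ is continuous. By polynomial approximation, $e^{\tau\Delta_i}\to\Pi+F_\tau(G)$ strongly.

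For fixed $\tau$ the heat kernels are uniformly bounded, by (2.1). So they converge weakly to the kernel $p_\tau$ of $\Pi+F_\tau(G)$. The two bounds in (2.1) pass to this weak limit:
$$e^{-(d^2+\epsilon(\tau))/(2\tau)}\le p_\tau\le e^{-(d^2-\epsilon(\tau))/(2\tau)}\qquad\text{almost everywhere}.$$
Thus $d^2=\lim_{\tau\to0}(-2\tau\log p_\tau)$ is determined by $G$. If $G=0$, then $p_\tau=1$ and $d=0$. ∎

**Lemma 7.3.** *Let $d,d'$ be the distances of two metrics as in (F5). Let $0<r\le D$ and $v=(r/D)^{2n}$. If $\|d-d'\|_1<rv^2$, there is a set $E$ with $\mu(E)>1-v$ that is $r$-dense for both metrics and satisfies $|d-d'|\le4r$ on $E\times E$.*

*Proof.* Put
$$E=\Big\{x:\int|d-d'|(x,y)\,d\mu(y)\le rv\Big\}.$$
Markov's inequality gives $\mu(X\setminus E)<v$. Every ball of radius $r$, for either metric, has measure at least $v$, so it meets $E$.

Let $x,x'\in E$. Averaging over the $d$-ball $B(x,r)$, we find a point $y$ in it with
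$$|d-d'|(x,y)+|d-d'|(x',y)\le2r.$$
Hence
$$d'(x,x')\le d(x,y)+d(y,x')+2r\le d(x,x')+4r.$$
Exchanging $d$ and $d'$ finishes the proof. ∎

**Proof of Theorems A and B.** By Section 4, the class $\alpha$ is rigid or we are in Setting I or II. Proposition 7.1 gives the limit current $T_\alpha$, and Lemma 7.2 gives $d_\alpha$. Neither depends on the ray sequence.

By (F5) and Gromov's compactness theorem, the spaces $(X,d_i,\mu)$ have subsequential measured Gromov–Hausdorff limits. Along any two such subsequences, the distance functions have the same $L^1$ limit $d_\alpha$. By Lemma 7.3, the Gromov–Hausdorff–Prokhorov distance between corresponding terms tends to zero. So all the limits are isomorphic, and this defines $Z_\alpha$. ∎

**Proof of Theorem C.** Take a ray sequence in the classes $\alpha+t_i\beta$, and put $D_i=\operatorname{diam}(X,\Theta_i)$.

If $\alpha$ is rigid, Proposition 7.1 and Lemma 7.2 give $\|d_i\|_1\to0$. Take two points at distance $D_i$. By Bishop–Gromov, the balls of radius $D_i/4$ around them have measure at least $4^{-2n}$. So $\|d_i\|_1\ge4^{-4n}D_i/2$, and $D_i\to0$.

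Conversely, suppose $D_i\to0$, and let $\psi$ be any $\theta$-psh function of mean zero. Since $\theta_i\ge\theta$, we have $\Delta_i(\psi-\varphi_{i,1})\ge-n$. Green's formula and the kernel bound in (F5) give
$$\psi-\varphi_{i,1}\le nC_nD_i^2.$$
The left side has mean zero, so $\|\psi-\varphi_{i,1}\|_1\le2nC_nD_i^2\to0$. Every such $\psi$ is therefore the limit of the same sequence, and $\alpha$ is rigid. ∎

## References

[BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).

[Be] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).

[Bo] S. Boucksom, *Divisorial Zariski decompositions on compact complex manifolds*, Ann. Sci. ÉNS 37 (2004).

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

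[C] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

[CT] T. Collins, V. Tosatti, *Kähler currents and null loci*, Invent. Math. 202 (2015).

[DDL] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).

[D] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

[DS] T.-C. Dinh, N. Sibony, *Groupes commutatifs d'automorphismes d'une variété kählérienne compacte*, Duke Math. J. 123 (2004).

[FT] S. Filip, V. Tosatti, *Canonical currents and heights for K3 surfaces*, Camb. J. Math. 11 (2023).

[FGS] X. Fu, B. Guo, J. Song, *Geometric estimates for complex Monge–Ampère equations*, arXiv:1706.01527.

[GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).

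[GZ] V. Guedj, A. Zeriahi, *Degenerate complex Monge–Ampère equations*, EMS Tracts in Mathematics 26 (2017).

[GPT] B. Guo, D. H. Phong, F. Tong, *On $L^\infty$ estimates for complex Monge–Ampère equations*, Ann. of Math. 198 (2023).

[HL] Z. Hu, K. Liu, *Good minimal models and termination with scaling for compact Kähler pairs*, arXiv:2611.41013.

[H] D. Huybrechts, *The Kähler cone of a compact hyperkähler manifold*, Math. Ann. 326 (2003).

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[RZ] X. Rong, Y. Zhang, *Continuity of extremal transitions and flops for Calabi–Yau manifolds*, J. Differential Geom. 89 (2011).

[SSV] N. Sibony, A. Soldatenkov, M. Verbitsky, *Rigid currents on compact hyperkähler manifolds*, arXiv:2303.11362.

[STZ] J. Song, G. Tian, Z. Zhang, *Collapsing behavior of Ricci-flat Kähler metrics and long time solutions of the Kähler–Ricci flow*, arXiv:1904.08345.

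[SZ] S. Sun, R. Zhang, *Collapsing geometry of hyperkähler 4-manifolds and applications*, Acta Math. 232 (2024).

[Tô] T. D. Tô, *Convergence of the weak Kähler–Ricci flow on manifolds of general type*, arXiv preprint, May 2019.

[T1] V. Tosatti, *Limits of Calabi–Yau metrics when the Kähler class degenerates*, J. Eur. Math. Soc. 11 (2009).

[T2] V. Tosatti, *Adiabatic limits of Ricci-flat Kähler metrics*, J. Differential Geom. 84 (2010).

[T3] V. Tosatti, *Collapsing Calabi–Yau manifolds*, Surveys in Differential Geometry 23 (2020).

[T4] V. Tosatti, *Ricci-flat metrics and dynamics on K3 surfaces*, Boll. Unione Mat. Ital. 14 (2021).

[T5] V. Tosatti, *Immortal solutions of the Kähler–Ricci flow*, arXiv:2405.04444.

[TZ] V. Tosatti, Y. Zhang, *Collapsing hyperkähler manifolds*, Ann. Sci. ÉNS 53 (2020).

[WN] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. 68 (2019).

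[Y] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
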